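\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\poly}{\mathrm{poly}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\DTIME}{\mathsf{DTIME}}
\newcommand{\DTISP}{\mathsf{DTISP}}
\newcommand{\BPTIME}{\mathsf{BPTIME}}
\newcommand{\BPTISP}{\mathsf{BPTISP}}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\QP}{\mathsf{QP}}
\newcommand{\EXP}{\mathsf{EXP}}
\newcommand{\BPP}{\mathsf{BPP}}

\title{Trading Time for Tables:\\ Time-Space Lower Bounds for Horn-SAT and for Randomized SAT}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Time-space lower bounds for satisfiability on random access machines are usually proved by trading time for alternations. This method has given no bound for problems solvable in linear time, and no bound for SAT against randomized algorithms with two-sided error. We prove a speedup theorem that trades time for lookup tables, and use it to obtain bounds of both kinds.

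For every integer $k\ge1$, Horn-SAT, which has a linear time algorithm, cannot be solved deterministically in $n^{1+1/(40k)}$ time and $k\log n$ space. Nor can it be solved in quasi-linear time and polylogarithmic space. SAT obeys the same two lower bounds against randomized algorithms with two-sided error. These results are unconditional.
\end{abstract}

\section{Introduction}

A standard way to prove a time-space lower bound on a general machine is to suppose that a fast small-space algorithm exists and then contradict a hierarchy theorem. The supposed algorithm gives a \emph{slowdown lemma}, which converts powerful computations into small-space ones. A \emph{speedup lemma} simulates small-space computations in less time, using some other resource. Williams~\cite{W10} calls such arguments \emph{resource-trading proofs}.

For SAT, the other resource has been alternation. One accelerates a small-space computation by guessing some of its configurations and universally checking the gaps between them~\cite{Nep,Kan}. This idea led from Fortnow's theorem~\cite{For}, through~\cite{FLvMV}, to the $n^{2\cos(\pi/7)-o(1)}$ time bound for deterministic algorithms with $n^{o(1)}$ space~\cite{W08}; see~\cite{vM} for a survey. Buss and Williams~\cite{BW} showed that the rules formalized in~\cite{W10} give nothing better. The paper~\cite{W10} ends by asking for new speedup and slowdown lemmas.

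The quantifiers that a speedup introduces must be removed again. Because of this, two basic questions have stayed out of reach.

The first is whether memory is needed to solve \emph{easy} problems quickly. Satisfiability of Horn formulas (Horn-SAT) is solvable in linear time~\cite{DG}. It is $\mathsf P$-complete, so it is believed to need a lot of space. But an algorithm for Horn-SAT removes no quantifiers, and to our knowledge it has been open whether all of linear time can be simulated in quasi-linear time and logarithmic space. The branching program lower bounds for decision problems~\cite{Ajt,BSSV} exceed linear time by at most polylogarithmic factors (see~\cite{YZ}). Ne\v{c}iporuk's size bound~\cite{Nec} says nothing once the space reaches $2\log n$. The polynomial tradeoffs that follow Borodin and Cook~\cite{BC} concern functions with many output bits.

The second question is whether the bounds for SAT survive randomization. An algorithm with two-sided error that removes an inner quantifier must be correct for every string chosen by the outer quantifier. Ensuring this costs a factor equal to the length of that string, which cancels the speedup. This cost is unavoidable for black-box simulations~\cite{Die}. Lower bounds against two-sided error are known for the second and higher levels of the polynomial hierarchy~\cite{DvM} and for linear time Merlin-Arthur protocols~\cite{Die,MW}. For SAT itself we know of no superlinear bound, and Mudigonda and Williams~\cite{MW} point to the same gap even for MAJ-SAT.

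\subsection{Main Results}

We give a resource-trading proof in which the resource is a precomputed table. It answers both questions for logarithmic and polylogarithmic space.

\smallskip
\noindent\emph{Lower Bounds Inside Linear Time.} For all integers $k,a\ge1$, no deterministic random access machine solves Horn-SAT in
\begin{equation}\label{main}
\text{space }\ k\log^a n\qquad\text{and time }\ n\cdot 2^{\frac1{40}\left(\frac{\log n}{k}\right)^{1/a}}
\end{equation}
(Theorem~\ref{det}). For $a=1$ the time bound is $n^{1+1/(40k)}$. For every $a$ it exceeds $n\cdot\poly(\log n)$. Thus deterministic linear time cannot be simulated in $n^{1+o(1)}$ time and $O(\log n)$ space, or in quasi-linear time and polylogarithmic space.

\smallskip
\noindent\emph{Randomized Lower Bounds for SAT.} No randomized random access machine with two-sided error solves SAT within the bounds~(\ref{main}) (Theorem~\ref{rand}). The same holds for 3-SAT, Vertex Cover and MAJ-SAT. On the way, we show that a randomized algorithm for Horn-SAT with $n^{1+1/(40k)}$ time and $k\log n$ space would imply $\EXP=\BPP$ (Theorem~\ref{collapse}).

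\smallskip
These bounds are smaller than the deterministic bounds for SAT, and they cover less space. Our exponent tends to $1$ as $k$ grows, and we prove nothing for general $n^{o(1)}$ space. We have not optimized the constant $40$.

\subsection{Some Remarks on the Speedup}

Suppose that linear time can be simulated in time $n^{1+\eps}$ and space $k\log n$. Then a time $T$ computation can be replaced by one that takes $T^{1+\eps}$ steps and has a state of about $k\log T$ bits. We would like to precompute the map that advances this state by many steps. We cannot do so directly, because there are more than $T$ states.

So we use the assumption a second time, at a smaller scale $s=T^{\Theta(1/k)}$. Advancing the state by $s$ steps takes about $s$ time. Hence each bit of the result is computed by an inner algorithm with only $s^{O(k)}\ll T$ configurations, which receives the old state as its \emph{input}. The behavior of the inner algorithm between two reads of that input can be tabulated.

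The difficulty is that the inner algorithm may read the old state at every step. To prevent this, we hide each bit of the state at a secret position in a block of about $s$ zeros. The inner algorithm can remember only $O(k)$ of these positions, and it must search to find another. We prove that for suitable positions, any $\sqrt s/2$ consecutive steps touch only $O(k)$ hidden bits. A few table lookups can therefore replace those steps. We gain a factor of about $\sqrt s$ and lose a factor of about $T^{\eps}$, which contradicts the time hierarchy when $\eps$ is a small multiple of $1/k$. Nothing is guessed, so when the algorithm is randomized there is no long witness to take a union bound over.

Several ingredients have precedents. Keeping a function intact under a restriction by spreading each variable over a block is Andreev's idea~\cite{And}, and restrictions with limited independence appear in~\cite{IMZ}. The union bound over the starting states of short segments follows Borodin and Cook~\cite{BC}. Table lookup is a classical way to save logarithmic factors~\cite{ADKF,HPV}. Nisan's generator was brought into time-space lower bounds by Diehl and van Melkebeek~\cite{DvM}. Our reduction to Horn-SAT adapts the simulations of random access by cyclic circuits due to Heath, Kolesnikov and Ostrovsky~\cite{HKO} and Heath~\cite{Hea}.

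\section{Preliminaries}

Logarithms are in base two, and $\Ot(f)$ means $f\cdot\poly(\log f)$. Hidden constants may depend on machines and integers that have been fixed, but never on inputs or random seeds. Tuples are encoded by concatenation with length prefixes.

Our machines are random access machines (RAMs) with read-only random access to the input. For definiteness, time is measured with logarithmic cost~\cite{CR}. The usual variants simulate one another with polylogarithmic overhead, which never matters below. We use two standard facts. First, there is a universal RAM $U$: for each RAM $M$ there is a string $\langle M\rangle$ such that $U$, on input $\langle M\rangle x$, simulates $t\ge|x|$ steps of $M(x)$ in $\Ot(t)$ steps. Second, the time hierarchy theorem~\cite{CR} gives $\DTIME[T(n)]\not\subseteq\DTIME[T(n)/n^{\delta}]$ for time constructible $T(n)\ge n^2$ with $\log T(n)=n^{o(1)}$ and any constant $\delta>0$.

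A machine uses \emph{space} $S$ if its configuration, meaning everything except the input, is stored in $S$ bits. A step reads at most one input bit and can be carried out in $\poly(S)$ time. A step of a \emph{randomized} machine may also flip a fair coin, which is forgotten unless it is stored. A randomized machine must obey its time and space bounds on every run, and err with probability at most $1/3$ on every input. We write $\DTISP[t,S]$ and $\BPTISP[t,S]$ for the corresponding classes.

For the rest of the paper, fix integers $k,a\ge1$ and put
\[
E(n)=\Big(\frac{\log n}{k}\Big)^{1/a},\qquad \beta(n)=2^{E(n)/40}.
\]
For $n\ge2$ we have $E(n)\le\log n$, and so $\beta(n)\le n^{1/40}$. Also, $2^{\delta E(n)}$ outgrows every $\poly(\log n)$ for each constant $\delta>0$. Since the $a$th root is subadditive, $n'=\Ot(n)$ implies $\beta(n')\le\beta(n)\cdot\poly(\log n)$.

\begin{definition}
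A \emph{$(k,a)$-algorithm} is a deterministic or randomized RAM that uses space at most $k\log^a n$ and time $\Ot(n\beta(n))$ on all sufficiently long inputs.
\end{definition}

Formulas are lists of clauses, with variables written in binary. We need a Horn-SAT algorithm to be correct only on Horn formulas, so a SAT algorithm is also a Horn-SAT algorithm.

A \emph{branching program with $\sigma$-bit states} assigns to each $u\in\{0,1\}^\sigma$ an input position and two successor states, one for each value of the bit at that position. It has a start state and two halting states, accept and reject. A halting state is its own successor. The program has \emph{length} $\ell$ if it halts within $\ell$ steps on every input. Its \emph{step cost} is the time needed to compute the position and the successors from $u$.

\subsection{Horn Formulas and the Slowdown Lemma}

Our accelerated machines make adaptive lookups in a large table. We therefore need a problem that captures \emph{random access} time with polylogarithmic overhead. The next theorem is a version of the constructions in~\cite{HKO,Hea}. We prove it in full because we need each bit of the reduction to be computable on its own.

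\begin{theorem}\label{horn}
Fix a deterministic RAM $M$, and let $n\le t$. For each $x\in\{0,1\}^n$ there is a Horn formula $\Phi_x$, with at most three literals per clause, that is unsatisfiable if and only if $M$ accepts $x$ within $t$ steps. The length of $\Phi_x$ is $\Ot(t)$ and depends only on $n$ and $t$. Each bit of $\Phi_x$ is a function of at most one bit of $x$. Given $n$, $t$ and a position in $\Phi_x$, that function and the position in $x$ can be computed in $\poly(\log t)$ time.
\end{theorem}

\begin{proof}
At a polylogarithmic cost in time, we may put $M$ in the following form. It has a control state of $O(\log t)$ bits, and a zero-initialized memory whose words and addresses have $\lambda=O(\log t)$ bits. Each step computes an address from the control state, then updates the control state and the addressed word by a polynomial time function. Step $i<n$ also receives the input bit $x_i$ and stores it. After $\Ot(t)$ steps, one bit of the control state tells whether the original machine accepted within $t$ steps.

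\smallskip
\noindent\emph{Reading each record once.} Represent the memory by a binary trie of depth $\lambda$. An internal node is a record holding two pointers, and a leaf is a record holding a word. A null pointer stands for an untouched subtree. The all-zero record represents two null pointers, or the zero word.

Simulate a step in $\lambda+1$ \emph{rounds}, one for each node on the path from the root to the addressed leaf. Round $\tau$ reads the record of its node and writes a replacement record $R_\tau$. At an internal node, the replacement has its pointer along the path changed to $\tau+1$, and the old pointer is kept for use in the next round. At the leaf, the replacement holds the updated word. The first of these replacements becomes the new root. A record leaves the trie when it is read, so it is never read twice.

Add idle rounds so that the number of rounds is a power of two, $N=\Ot(t)$. If round $\tau$ is idle or follows a null pointer, let it read a dummy record $R_{N+\tau}=0$. The computation now has the form
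\[
\pi_\tau=\mathrm{addr}(\tau,Z_\tau),\qquad (Z_{\tau+1},R_\tau)=\mathrm{step}(\tau,Z_\tau,R_{\pi_\tau},X_\tau)\qquad(0\le\tau<N).
\]
Here $Z_\tau$ and $R_\tau$ have $O(\log t)$ bits, and the two functions take $\poly(\log t)$ time. The bit $X_\tau$ is either $0$ or a bit of $x$, at a position determined by $\tau$. The addresses $\pi_\tau$ are \emph{distinct}, and each satisfies $\pi_\tau<\tau$ or $\pi_\tau=N+\tau$. The answer is a bit of $Z_N$.

\smallskip
\noindent\emph{Routing the requests.} Write addresses as strings of $L=\log(2N)$ bits, and call the read of $R_{\pi_\tau}$ \emph{request} $\tau$. For every string $\alpha$ with $|\alpha|\le L$, create \emph{ports} $(\alpha,j)$ for $0\le j<2^{L-|\alpha|}$. Assign the requests whose addresses begin with $\alpha$, in order of time, to the ports $(\alpha,0),(\alpha,1),\dots$. There is room because the addresses are distinct. Request $\tau$ visits its port for each prefix of $\pi_\tau$. It starts at $(\emptyset,\tau)$, where $\emptyset$ is the empty string, and ends at $(\pi_\tau,0)$.

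For $|\alpha|<L$ and $b\in\{0,1\}$, also create \emph{switches} $(\alpha,b,h,v)$ for $0\le h\le L-|\alpha|$ and $0\le v<2^{L-|\alpha|}$. A request going from port $(\alpha,j)$ to port $(\alpha b,i)$ passes through the switches $(\alpha,b,h,v_h)$ in order of $h$, where $v_h$ takes its $h$ low-order bits from $i$ and its other bits from $j$. Thus $v_0=j$, the last $v_h$ equals $i$, and each move changes at most one prescribed bit.

No two requests share a switch. Indeed, suppose two of them go from $j<j'$ to $i<i'$. Ports are filled in order, so $j'-j\ge i'-i>0$. If they had the same $v_h$, then $2^h$ would divide $i'-i$, giving $j'-j\ge2^h$. But $j$ and $j'$ would also agree outside their $h$ low-order bits, giving $j'-j<2^h$.

\smallskip
\noindent\emph{Registers and rules.} We introduce registers of $O(\log t)$ bits. Each has an \emph{intended value}, which may be undefined.
\begin{itemize}
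\item The registers $Z_\tau$, $X_\tau$ and $R_i$ have the values above.
\item Each port or switch $z$ has registers $Q_z$ and $Y_z$. If request $\tau$ passes through $z$, then $Y_z=R_{\pi_\tau}$, and $Q_z$ holds $\pi_\tau$. At a switch, $Q_z$ also holds the number of the port that the request is heading for. If no request passes through $z$, both registers are undefined.
\item Each port $(\alpha,j)$ with $|\alpha|<L$ has a register $C_{\alpha,j}=(c_0,c_1)$. Here $c_b$ counts the ports $(\alpha,j')$ with $j'<j$ whose request has an address beginning with $\alpha b$. The register is defined if all ports $(\alpha,j')$ with $j'<j$ are used.
\end{itemize}
A \emph{rule} has a constant number of source registers, and a condition on them called its guard. If the guard holds, the rule sets a target register to a function of the sources. Our rules are as follows, with trivial guards except in item~3.
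\begin{enumerate}
\item Set $Z_0$ and all $X_\tau$, $R_{N+\tau}$ and $C_{\alpha,0}$ to their values. These rules have no sources.
\item Set $Q_{(\emptyset,\tau)}$ from $Z_\tau$. Set $C_{\alpha,j+1}$ from $C_{\alpha,j}$ and $Q_{(\alpha,j)}$.
\item For each possible move $z\to z'$ in the network, there are two rules. Both have the guard that the request described by $Q_z$ goes next to $z'$. The forward rule sets $Q_{z'}$ from $Q_z$. When $z$ is a port $(\alpha,j)$, it also has the source $C_{\alpha,j}$, whose entry $c_b$ is the number of the next port. The backward rule has sources $Q_z$ and $Y_{z'}$, and copies $Y_{z'}$ to $Y_z$.
\item For each full address $\pi$, a rule with sources $Q_{(\pi,0)}$ and $R_\pi$ copies $R_\pi$ to $Y_{(\pi,0)}$. Finally, set $Z_{\tau+1}$ and $R_\tau$ from $Z_\tau$, $Y_{(\emptyset,\tau)}$ and $X_\tau$.
\end{enumerate}
Because the routes are disjoint, the rules are \emph{sound}: if the sources of a rule are defined and its guard holds on their intended values, then its target is defined and the rule produces the intended value.

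The rules also suffice to derive $Z_N$. Suppose that $Z_0,\dots,Z_\tau$, the records $R_0,\dots,R_{\tau-1}$, and the registers $Q_z$ of all earlier requests have been derived. The counters that request $\tau$ needs depend only on earlier requests, so they can be derived. The forward rules then carry request $\tau$ to $(\pi_\tau,0)$, where $R_{\pi_\tau}$ is available. The backward rules return that record, and item~4 gives $Z_{\tau+1}$ and $R_\tau$.

\smallskip
\noindent\emph{Clauses.} For each rule, take a circuit of fan-in two and size $\poly(\log t)$ that computes its guard and its output. Arrange that the guard gate is reachable from every source bit. Give each register bit and each gate $V$ two variables, $[V=0]$ and $[V=1]$. Constant gates become unit clauses. A gate $V=f(V_1,V_2)$ gives the four clauses
\[
[V_1=b_1]\wedge[V_2=b_2]\ \to\ [V=f(b_1,b_2)].
\]
If $G$ is the guard gate and gate $V$ computes the target bit $V'$, add $[G=1]\wedge[V=b]\to[V'=b]$ for both values of $b$. Finally add the negative clause $\neg[V^*=1]$, where $V^*$ is the answer bit of $Z_N$.

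This Horn formula is unsatisfiable exactly when forward chaining from the other clauses derives $[V^*=1]$. A guard variable can be derived only after a value has been derived for every source bit. So soundness and induction on the derivation show that every derived register bit has its intended value. Since $Z_N$ is derived, the formula is unsatisfiable exactly when $M$ accepts $x$ within $t$ steps.

The rules are named by tuples from a set of size $\Ot(t)$, and the circuit of a rule can be built from its name in $\poly(\log t)$ time. Give every tuple the same number of fixed-width clause positions, and fill the unused positions with tautologies. The input affects only the unit clause giving the value of each $X_\tau$. This proves the claims about individual bits.
\end{proof}

To handle randomness we use Nisan's generator.

\begin{theorem}[\cite{Nis}]\label{nisan}
For all $S$ and $\ell$ there is a map $G$ from $O((S+\log\ell)\log\ell)$ bits to $\ell$ bits with the following property. Consider any process that reads $\ell$ bits once each, in order, and keeps $S$ bits of state between reads. Its acceptance probabilities on a uniform string and on $G(\rho)$, for uniform $\rho$, differ by at most $1/20$. Any bit of $G(\rho)$ can be computed from $S$, $\ell$, $\rho$ and its index in $\poly(S+\log\ell)$ time.
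\end{theorem}

Several statements below assume that Horn-SAT has a $(k,a)$-algorithm. In each of them, \emph{if that algorithm is deterministic, then the seeds are empty and the error probability is zero}.

\begin{lemma}[Slowdown Lemma]\label{slow}
Assume that Horn-SAT has a $(k,a)$-algorithm. Fix a deterministic RAM $M$ and an integer $d\ge1$. For all large $t$ and all $n\le t$, there are branching programs $B_\rho$ on $n$-bit inputs, indexed by seeds $\rho$ of length $\poly(\log t)$, with two properties.
\begin{itemize}
\item Every $B_\rho$ has states of at most $3k\log^a t$ bits and length $\Ot(t\beta(t))$. One fixed algorithm, given $n$, $t$ and $\rho$, achieves step cost $\poly(\log t)$.
\item For every $x$, except with probability $2^{-\log^d t}$ over $\rho$, the program $B_\rho$ accepts $x$ if and only if $M$ accepts $x$ within $t$ steps.
\end{itemize}
\end{lemma}

\begin{proof}
Run the Horn-SAT algorithm on $\Phi_x$ and negate its answer. By Theorem~\ref{horn}, each of its steps can be simulated in $\poly(\log t)$ time with one read of $x$. The run has $\Ot(t\beta(t))\le t^{3/2}$ steps, and its configurations have $(1+o(1))k\log^a t$ bits.

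If the algorithm is randomized, take the coin of step $i$ to be bit $i$ of the generator of Theorem~\ref{nisan}. The error probability is then less than $2/5$. Repeat the run $O(\log^d t)$ times with independent generator seeds, and take the majority. The seed $\rho$ is the concatenation of these seeds, and is not part of the state. The state consists of the configuration, a step counter of $\lceil\frac32\log t\rceil$ bits, and two counters of $O(\log\log t)$ bits for the vote. For large $t$ this is at most $3k\log^a t$ bits.
\end{proof}

\section{Trading Time for Tables}

We begin with an unconditional fact about branching programs. Consider an input made of $g$ blocks of $m$ cells, where the cells of a block are indexed by $\mathbb Z_m$. For $p\in\mathbb Z_m^g$ and $y\in\{0,1\}^g$, let $I(p,y)$ be the input that has $y_i$ in cell $p_i$ of block $i$, for each $i$, and zeros elsewhere. We call these $g$ cells the \emph{chosen} cells.

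\begin{lemma}[Contraction Lemma]\label{contract}
Let $m\ge16$ be prime and let $g\le m$. Let $B$ be a branching program on $g$ blocks of $m$ cells, with $\sigma$-bit states, length $\ell$ and step cost $\Lambda$. In deterministic time
\[
2^{4\sigma}m^2\cdot\poly(\Lambda,\sigma,g,\log m)
\]
one can find a vector $p\in\mathbb Z_m^g$ and build a table. Given this table and any $y\in\{0,1\}^g$, the output of $B$ on $I(p,y)$ can be computed in time $(1+\ell/\sqrt m)\cdot\poly(\sigma,g,\log m)$.
\end{lemma}

\begin{proof}
Let $w=\lfloor\sqrt m/2\rfloor$, and let $r$ be the least integer with $m^{r/2}>2^\sigma$. Then $m^r\le2^{2\sigma}m$. Since $m\ge16$, we also have $2^r\le2^{\sigma/2+1}$ and $w\ge\sqrt m/4$. Call $p$ \emph{good} if, for every state $u$ and every $y$, the $w$ steps of $B$ starting from $u$ on $I(p,y)$ read fewer than $r$ distinct chosen cells.

Choose a uniformly random polynomial $f$ of degree less than $r$ over $\mathbb Z_m$, and put $p_i=f(i)$. Any $r$ distinct coordinates of $p$ are independent and uniform. We claim that $p$ is good with positive probability.

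Define a \emph{scenario} to be a state $u$, times $1\le t_1<\dots<t_r\le w$, and bits $b_1,\dots,b_r$. A scenario determines a run of $B$ from $u$, as follows. At step $t_j$, the cell being read is assigned the value $b_j$, which it keeps afterwards. A cell that has not been assigned a value reads as zero. This run does not depend on $p$. Say that the scenario \emph{occurs} if the cells read at steps $t_1,\dots,t_r$ lie in distinct blocks and are all chosen cells. Each scenario occurs with probability at most $m^{-r}$.

Suppose $p$ is not good, as witnessed by $u$ and $y$. Consider the first $r$ distinct chosen cells read in the run from $u$ on $I(p,y)$. Let $t_j$ be the step at which the $j$th of them is first read, and let $b_j$ be its value. The run of this scenario agrees with the actual run through step $t_r$, so the scenario occurs. There are at most $2^\sigma(2w)^r$ scenarios. Hence
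\[
\Pr[p\text{ is not good}]\ \le\ 2^\sigma(2w)^r m^{-r}\ \le\ 2^\sigma m^{-r/2}\ <\ 1 .
\]

To find a good $p$, try all $m^r$ polynomials. For each candidate and each state $u$, simulate $w$ steps from $u$, branching on $y_i$ whenever the chosen cell of block $i$ is read for the first time. Abandon the candidate if some branch reads $r$ distinct chosen cells. This happens exactly when the candidate is not good. For the first good candidate, store the resulting decision trees as the table. The tree of $u$ has depth less than $r$, and its leaf for $y$ holds the state reached from $u$ after $w$ steps on $I(p,y)$. The number of simulated steps is at most
\[
m^r\cdot2^\sigma\cdot2^r\cdot w\ \le\ 2^{7\sigma/2}m^{3/2}.
\]

Given $y$, begin at the start state and repeatedly follow the tree of the current state. A halting state is reached after at most $\lceil\ell/w\rceil$ trees, and it is the output of $B$ on $I(p,y)$.
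\end{proof}

\subsection{Translation to a Speedup}

Combining the Slowdown and Contraction Lemmas, we can preprocess any time $s$ computation with a short variable input so that later evaluations take about $\sqrt s$ time. What matters is that the preprocessing time is exponential in the space bound at scale $s$, while the variable input may be much longer than that space bound.

\begin{lemma}[Table Lemma]\label{table}
Assume that Horn-SAT has a $(k,a)$-algorithm. Fix a deterministic RAM $F$ and an integer $d\ge1$. Let $s$ be large, let $|z|\le s$, and let $g\le\log^d s$. Suppose that for every $y\in\{0,1\}^g$, the machine $F(z,y)$ outputs a bit within $s\log^d s$ steps.

Given $s$, $g$, $z$ and a seed of length $\poly(\log s)$, one can build a table in time
\[
2^{13k\log^a s}\,s^2\cdot\poly(\log s).
\]
The table answers any query $y\in\{0,1\}^g$ with a bit, in time $\Ot(s^{21/40})$. These time bounds hold for every seed. Except with probability $2^{-\log^d s}$ over the seed, the answer is $F(z,y)$ for all $y$.
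\end{lemma}

\begin{proof}
Let $m$ be the least prime that is at least $s$, so $m\le2s$. Define a machine $F'$ whose input is $(m,g,z)$ followed by $g$ blocks of $m$ cells. It sets $y_i$ to the OR of block $i$, and accepts if $F(z,y)=1$. Its input length and running time are at most some $t=\Ot(s)$, with $t\ge s$.

Apply the Slowdown Lemma to $F'$, with $d+2$ in place of $d$. Fix the part $(m,g,z)$ of the input. This gives programs $B_\rho$ on the $g$ blocks, with length $\Ot(s^{41/40})$, step cost $\poly(\log s)$, and states of $\sigma\le3k\log^a t$ bits. For large $s$ we have $4\sigma\le13k\log^a s$. The Contraction Lemma, applied to $B_\rho$, gives a vector $p$ and a table with the stated time bounds.

The vector $p$ depends on $\rho$, so we take a union bound over all $(2m)^g$ pairs $(p,y)$. On $I(p,y)$, the machine $F'$ computes $F(z,y)$. The probability that $B_\rho$ errs on any of these inputs is at most $(2m)^g\,2^{-\log^{d+2}t}\le2^{-\log^d s}$.
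\end{proof}

\begin{theorem}[Speedup Theorem]\label{speed}
Assume that Horn-SAT has a $(k,a)$-algorithm. For every deterministic RAM $M$ there is a deterministic RAM $M'$ such that the following holds for all large $T$ and all $x$ with $|x|\le2^{E(T)/20}$. On input $(T,\rho,x)$, where $\rho$ is a seed of length $\poly(\log T)$, the machine $M'$ halts within
\[
T\cdot2^{-E(T)/250}
\]
steps. Except with probability $1/T$ over $\rho$, it accepts if and only if $M$ accepts $x$ within $T$ steps.
\end{theorem}

\begin{proof}
Write $E=E(T)$ and set $s=2^{\lfloor E/16\rfloor}$. Then
\begin{equation}\label{scale}
\log s\le k\log^a s\le\tfrac1{16}\log T\qquad\text{and}\qquad\log T=O(\log^a s).
\end{equation}
In particular, $\poly(\log T)$ and $\poly(\log s)$ are interchangeable.

Split the seed into two parts, $\rho_1$ and $\rho_2$. Let $B=B_{\rho_1}$ be the program that the Slowdown Lemma gives for $M$ and $T$, with error probability at most $1/(2T)$. It has length $\Ot(T\beta(T))$ and states of $\sigma=\poly(\log T)$ bits.

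Put $z=(T,\rho_1,x)$. For large $T$ we have $|z|\le s$, because $|x|\le2^{E/20}$. Let $F(z,(u,i))$ be bit $i$ of the state that $B$ reaches on input $x$, starting from $u$, after $s$ steps. (If $i$ is out of range, let the value be zero.) The pair $(u,i)$ has $\poly(\log s)$ bits, and $F$ runs in time $\Ot(s)$. So the Table Lemma applies for a large enough constant $d$, and we may take its error probability to be at most $1/(2T)$.

The machine $M'$ builds the table for $F$ and $z$, using the seed $\rho_2$. By~(\ref{scale}) this takes time
\[
\Ot(T^{13/16}\cdot T^{2/16})\ \le\ \Ot(T\cdot2^{-E/16}).
\]
Then $M'$ simulates $B$ from its start state, advancing $s$ steps at a time by making $\sigma$ queries to the table. It stops after $\Ot(T\beta(T)/s)$ advances, which suffice for $B$ to halt, and accepts if it has reached the accepting state. This takes time
\[
\Ot\big(T\beta(T)\,s^{-19/40}\big)\ =\ \Ot\big(T\cdot2^{E/40-19E/640}\big)\ =\ \Ot\big(T\cdot2^{-3E/640}\big).
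\]
Since $3/640>1/250$, the total is at most $T\cdot2^{-E/250}$ for large $T$, whatever the seed is. The answer is correct unless $B$ errs on $x$ or the table errs, and this has probability at most $1/T$.
\end{proof}

\subsection{Results}

In the deterministic case, one application of the Speedup Theorem is enough.

\begin{theorem}\label{det}
For all integers $k,a\ge1$, Horn-SAT has no deterministic $(k,a)$-algorithm.
\end{theorem}

\begin{proof}
Suppose it has one, and let $T(n)=2^{k(20\lceil\log n\rceil)^a}$. Then $E(T(n))\ge20\log n$, so inputs of length $n$ are short enough for Theorem~\ref{speed}. The same is true if $T(n)$ is multiplied by a constant. There are no seeds and no errors, so
\[
\DTIME[T(n)]\subseteq\DTIME[T(n)/n^{2/25}].
\]
This contradicts the time hierarchy theorem.
\end{proof}

In the randomized case, one application gives no contradiction, since the faster machine uses randomness. But once its short seed is appended to the input, the faster machine is deterministic, and we can speed it up again.

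\begin{theorem}\label{collapse}
If Horn-SAT has a randomized $(k,a)$-algorithm, then $\EXP\subseteq\BPTIME[2^{O(\log^a n)}]$. In particular, if $a=1$ then $\EXP=\BPP$.
\end{theorem}

\begin{proof}
Let $U'$ be the machine that Theorem~\ref{speed} gives for the universal machine $U$. Let $M$ decide a language in time $2^{n^b}$, for an integer $b\ge1$, and let $x$ be an input of large length $n$. Define
\[
T_j=2^{n^{b+1}-j},\qquad z_0=\langle M\rangle x,\qquad z_{j+1}=\langle U'\rangle(T_j,\rho_j,z_j),
\]
where the $\rho_j$ are independent uniform seeds. Each step adds only $\poly(n)$ bits. So there is a constant $c$ with $|z_j|\le n^c$ for all $j\le n^{b+1}$. Let $J$ be the index with
\[
\log T_J=k\,(20c\lceil\log n\rceil)^a .
\]
For $j\le J$ we have $|z_j|\le2^{E(T_j)/20}$, so Theorem~\ref{speed} applies to $z_j$ and $T_j$.

Let $v_j$ be the bit telling whether $U$ accepts $z_j$ within $T_j$ steps. Then $v_0$ is the answer of $M$ on $x$. For $j<J$ and every seed, $U$ halts on $z_{j+1}$ within $\Ot(T_j\cdot2^{-E(T_j)/250})\le T_{j+1}$ steps, with the answer of $U'(T_j,\rho_j,z_j)$. Hence, conditioned on any value of $z_j$, we have $v_{j+1}\ne v_j$ with probability at most $1/T_j$. Therefore
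\[
\Pr[v_J\ne v_0]\ \le\ \sum_{j<J}1/T_j\ <\ 1/T_J .
\]
A randomized algorithm can write down $z_J$ in polynomial time, since this requires no simulation. It then computes $v_J$ by running $U$ for $T_J=2^{O(\log^a n)}$ steps.
\end{proof}

For SAT, the assumed algorithm also provides the derandomization that makes this collapse impossible.

\begin{theorem}\label{rand}
For all integers $k,a\ge1$, SAT has no randomized $(k,a)$-algorithm.
\end{theorem}

\begin{proof}
Suppose it has one, and let $\QP=\DTIME[2^{\poly(\log n)}]$. The algorithm also solves Horn-SAT, so Theorem~\ref{collapse} gives $\EXP\subseteq\BPTIME[2^{\poly(\log n)}]$.

The algorithm has at most $2^{k\log^a n}$ configurations and polynomial running time. Computing the distribution of its configuration step by step decides SAT deterministically in time $2^{O(\log^a n)}$. Thus $\NP\subseteq\QP$. Quasi-polynomial bounds are closed under composition, so removing two quantifiers gives $\Sigma_2^p\subseteq\QP$. Since $\BPP\subseteq\Sigma_2^p$~\cite{Lau}, padding gives $\BPTIME[2^{\poly(\log n)}]\subseteq\QP$. Hence $\EXP\subseteq\QP$, contradicting the time hierarchy theorem.
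\end{proof}

\begin{corollary}
Neither $\DTISP[n^{1+o(1)},O(\log n)]$ nor $\DTISP[n\cdot\poly(\log n),\poly(\log n)]$ contains $\DTIME[n]$. Neither $\BPTISP[n^{1+o(1)},O(\log n)]$ nor $\BPTISP[n\cdot\poly(\log n),\poly(\log n)]$ contains SAT.
\end{corollary}

\begin{proof}
An algorithm with any of these bounds is a $(k,a)$-algorithm for some $k$ and $a$. So the second sentence follows from Theorem~\ref{rand}. Horn-SAT is solvable in quasi-linear time~\cite{DG}, so padding it by a polylogarithmic factor gives a language in $\DTIME[n]$. Simulating this padding preserves both pairs of bounds, and the first sentence follows from Theorem~\ref{det}.
\end{proof}

The proof of Theorem~\ref{rand} uses only two facts about SAT: it is $\NP$-hard, and the formulas $\Phi_x$ are instances of it. The theorem therefore holds for any $\NP$-hard problem into which the $\Phi_x$ can be translated while keeping the length and locality properties of Theorem~\ref{horn}. This covers 3-SAT directly. It covers Vertex Cover on edge lists, by the usual reduction with one triangle per clause. It also covers MAJ-SAT, which asks whether more than half of all assignments are satisfying: add the same new variable to every clause.

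\section{Discussion}

The proofs above use an assumed small-space algorithm twice. At a large scale, it shortens the state of a computation. At a small scale, it makes the update of that state simple enough to tabulate. No quantifier is introduced, which is why the argument applies inside linear time and tolerates two-sided error. Two directions remain open.

\begin{enumerate}
\item \emph{Allow more space, or keep the exponent fixed.} With space bound $S$, the table at scale $s$ has at least $2^{S(s)}$ entries, and must be built in less than $T$ time. It saves at most a factor of $s$, while passing on the state costs a factor of $S(T)$. For general $S(n)=n^{o(1)}$ this cost exceeds the saving. Even for $O(\log n)$ space, we do not know how to prove a bound $n^{1+\eps}$ with $\eps$ independent of the constant in the space bound.

\item \emph{Reach other problems and models.} Our argument does not cover the evaluation of acyclic circuits, because the table lookups are adaptive and no quasi-linear reduction from random access time to acyclic circuits is known. For Horn-SAT against randomized algorithms we have only the conditional Theorem~\ref{collapse}. A nondeterministic machine can guess the chosen cells, so that model would need a replacement for the Contraction Lemma.
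\end{enumerate}

\end{document}
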